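\documentclass[10pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}

\renewcommand{\bar}{\overline}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\epsilon}{\varepsilon}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Def}{\mathcal{D}}
\newcommand{\err}{\mathfrak{s}}
\newcommand{\WAH}{\mathscr{M}_{\textup{weak}}}
\newcommand{\Defn}[1]{{\boldmath\it\bfseries #1}}

\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Vol}{Vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\title[Uniqueness of Einstein fillings]{Volume rigidity for asymptotically hyperbolic manifolds and uniqueness of Einstein fillings}
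\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every oriented convex cocompact hyperbolic $4$-manifold the hyperbolic metric is the only Poincar\'e--Einstein metric with its conformal infinity, and that each nearby conformal class also has exactly one Einstein filling.
Nothing is assumed about the curvature of the competing metrics or about the Yamabe type of the boundary.
The proof rests on a sharp inequality, valid in all dimensions at least three, which says that hyperbolic metrics minimize renormalized volume among metrics with $\Ric\geq -n$ and the same asymptotics.
As applications, we obtain an obstruction of Hitchin--Thorpe type to the existence of fillings, and we extend the uniqueness theorem to weakly asymptotically hyperbolic Einstein metrics.
\end{abstract}

\maketitle

\section*{Introduction}

A principal use of the elliptic theory of asymptotically hyperbolic manifolds, developed in \cite{Mazzeo}, \cite{Lee}, and \cite{AILS}, is the construction of Einstein metrics with prescribed conformal infinity.
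It shows that if $M_0$ is a convex cocompact hyperbolic manifold of dimension at least four, then every conformal class near its conformal infinity is induced by an Einstein metric near the hyperbolic one; see \cite{GL}, \cite{Biquard}, \cite{Lee}.
The method is perturbative, and leaves open whether $M_0$ carries other Einstein metrics with the same conformal infinity.
In general the conformal infinity does not determine an Einstein metric, even on a fixed manifold \cite{HP}, \cite{Anderson03}.

Global uniqueness is known for the round sphere \cite{AD}, \cite{Qing}, \cite{DJ}, \cite{LQS} and for conformal classes near it \cite{CGQ}, \cite{CGJQ}.
There are also results for certain classes on $S^1\times S^{n-1}$ \cite{CYZ}, \cite{CG}, and for boundaries with a large symmetry group \cite{Anderson08}.
Outside the symmetric case these arguments require a positive Yamabe constant, as does the recent existence theorem in \cite{MWYZ}.
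That hypothesis excludes every hyperbolic $4$-manifold whose limit set has dimension at least $1/2$; see \cite{Nayatani}.
To our knowledge, global uniqueness has remained open even for $\Sigma\times\bbR$, where $\Sigma$ is a closed hyperbolic $3$-manifold.

Here we settle the question for all oriented convex cocompact hyperbolic $4$-manifolds, and for all conformal classes near their conformal infinities; see Theorem \ref{thm:unique}.
This is an infinite-volume counterpart of the theorem of Besson, Courtois, and Gallot \cite{BCG} that a closed hyperbolic $4$-manifold has only one Einstein metric up to scaling and diffeomorphism.
For the complex hyperbolic plane an analogous statement was proved by Rollin \cite{Rollin}, using the Seiberg--Witten equations.

The main step is a volume inequality, Theorem \ref{thm:volume}, which holds in every dimension $n+1\geq3$.
Its proof uses the barycenter map of \cite{BCG}.
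That method has been applied to manifolds of finite volume \cite{BCS}, to convex cores \cite{Storm}, to representations \cite{FK}, and to filling problems for compact domains \cite{BI}.
On an asymptotically hyperbolic manifold there is an additional difficulty.
The barycenter map displaces points near infinity by an amount of order $\rho^n$, and the level sets of $\rho$ have area of order $\rho^{-n}$, so the displacement contributes to the renormalized volume.
We show that this contribution has a sign: up to negligible terms, the outward displacement is at least a fixed multiple of the deficit in the Bishop inequality.
The use of Bishop's inequality to bound a volume on the conformal boundary goes back to \cite{DJ} and \cite{LQS}.
Earlier comparison theorems for renormalized volume, such as those in \cite{BC}, \cite{HJS}, and \cite{DKM}, need only a bound on scalar curvature, but they are either three-dimensional or perturbative.

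To treat nearby conformal classes we replace hyperbolic space, as the target of the barycenter map, by the perturbed Einstein metric.
The resulting error in the Jacobian estimate is not integrable, and we cancel its leading term by correcting the map.
What is left is integrable because the Weyl curvature decays to second order.
In this way we need no a priori control of the unknown metric near the boundary.
The last step, from almost minimal volume to an almost isometry, is in the spirit of \cite{BBCG}.

We emphasize that the uniqueness theorems, unlike the volume inequality, use the Chern--Gauss--Bonnet formula and are proved only in dimension four.

\section{Statement of results}
\label{Results}

Let $\bar M$ be a compact, connected, oriented $(n+1)$-manifold with interior $M$ and nonempty, possibly disconnected, boundary $\partial M$.
Let $\rho$ be a smooth defining function.
We call a smooth metric $g$ on $M$ \Defn{Poincar\'e--Einstein} if $\Ric[g]=-ng$ and $\rho^2g$ extends to a $C^2$ metric on $\bar M$ that induces a smooth metric $\gamma$ on $\partial M$.
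The class $[\gamma]$ is the \Defn{conformal infinity} of $g$.
A Poincar\'e--Einstein manifold of constant curvature is the same as a convex cocompact hyperbolic manifold with nonempty boundary at infinity.

Fix such a hyperbolic manifold $(M_0,\breve g)$, with boundary metric $\gamma_0$, and fix $\beta\in(0,1)$.

\begin{theorem}
\label{thm:unique}
Suppose that $\dim M_0=4$.
Then $\gamma_0$ has a $C^{2,\beta}$ neighborhood $\mathcal U$ with the following property.
For every smooth $\gamma\in\mathcal U$ there is a Poincar\'e--Einstein metric $h$ on $M_0$ with conformal infinity $[\gamma]$, and every other such metric is isometric to $h$ by a map that extends continuously to the identity of $\partial M_0$.
In particular, $\breve g$ is the only Poincar\'e--Einstein metric on $M_0$ with conformal infinity $[\gamma_0]$.
\end{theorem}

The existence of $h$ is Theorem A of \cite{Lee}; the new assertion is uniqueness.
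It is a special case of a result in which the topology may vary.
We say that $M$ \Defn{dominates} $M_0$ if there is a continuous map $\bar M\to\bar M_0$ that restricts to an orientation-preserving diffeomorphism $\partial M\to\partial M_0$.
We use this map to identify the boundaries, and write $\chi$ and $\tau$ for the Euler characteristic and the signature.

\begin{theorem}
\label{thm:dominate}
Suppose that $\dim M_0=4$.
The neighborhood $\mathcal U$ can be chosen so that the following holds for every $M$ dominating $M_0$.
If $g$ is a Poincar\'e--Einstein metric on $M$ with conformal infinity $[\gamma]$, where $\gamma\in\mathcal U$, then
\begin{equation}
\label{HT}
\chi(M)-\chi(M_0)\geq \tfrac32\,|\tau(M)-\tau(M_0)|.
\end{equation}
If $\chi(M)=\chi(M_0)$, then $(M,g)$ is isometric to $(M_0,h)$ by a map that extends continuously to the identity of the boundary.
\end{theorem}

Thus no class in $\mathcal U$ has an Einstein filling on $M_0\#(S^1\times S^3)$, or on $M_0\#k\,\mathbb{CP}^2\#l\,\overline{\mathbb{CP}}{}^2$ with $k>5l$.
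The corresponding obstruction for closed manifolds is due to Sambusetti \cite{Sambusetti}.
Some topological hypothesis is needed: the product $S^1\times S^2$, with a short circle, is the conformal infinity of a hyperbolic metric on $S^1\times B^3$ and of two different Einstein metrics on $B^2\times S^2$; see \cite{HP}.

We now describe the volume inequality, for which $n\geq2$ is arbitrary.
Let $\tilde M$ be the universal cover of $M$.
A \Defn{developing map} is a smooth map $f\colon\tilde M\to\bbH^{n+1}$ such that
\begin{itemize}
\item $f$ is equivariant for some homomorphism from $\pi_1(M)$ to the group of orientation-preserving isometries, and
\item over a collar of $\partial M$, $f$ is an orientation-preserving local diffeomorphism, and the hyperbolic metric $h$ that it induces is smoothly conformally compact.
\end{itemize}
The homomorphism need not be discrete or injective.
A locally conformally flat class on $\partial M$ arises from a developing map whenever its holonomy extends to $\pi_1(M)$, and in particular whenever it is the conformal infinity of a hyperbolic manifold dominated by $M$.

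On the collar we write $h=\rho^{-2}(d\rho^2+\gamma_\rho)$, with $\rho$ a geodesic defining function.
A smooth metric $g$ on $M$ is \Defn{asymptotic to $f$} if $k=g-h$, viewed as an endomorphism by means of $h$, satisfies
\begin{equation}
\label{asymptotic}
\rho^{-n}k\ \text{ extends continuously to }\partial M,
\end{equation}
and the boundary value $\mu$ is trace-free and has vanishing normal--normal component.
No condition is imposed on the derivatives of $k$.
The \Defn{relative volume} of such a metric is
\begin{equation*}
V(g,f)=\liminf_{\epsilon\to0}\int_{\{\rho>\epsilon\}}\left(dV_g-f^*dV_{\bbH^{n+1}}\right).
\end{equation*}

\begin{theorem}
\label{thm:volume}
Let $n\geq2$ and let $f$ be a developing map.
If $g$ is asymptotic to $f$ and $\Ric[g]\geq-ng$, then $V(g,f)\geq0$.
If $V(g,f)=0$, then there is an equivariant isometry $(\tilde M,g)\to\bbH^{n+1}$ whose distance from $f$ tends to zero as $\rho\to0$.
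\end{theorem}

Einstein metrics automatically have the required asymptotics; see Lemma \ref{lem:normal}.
We therefore obtain the following, where renormalized volumes are computed with the same boundary metric.

\begin{corollary}
Let $n\geq3$, let $M$ dominate $M_0$, and let $g$ be a Poincar\'e--Einstein metric on $M$ with conformal infinity $[\gamma_0]$.
Then the renormalized volume of $g$ is at least that of $\breve g$, and equality implies that $(M,g)$ is isometric to $(M_0,\breve g)$.
\end{corollary}

Finally, uniqueness persists when the competing metric is not assumed to have a $C^2$, or even a $C^1$, compactification.
We use the weighted H\"older spaces $C^{k,\alpha}_\delta$ and the class $\WAH^{k,\alpha;1}$ of weakly asymptotically hyperbolic metrics defined in \cite{AILS}.

\begin{theorem}
\label{thm:weak}
Let $h$ be as in Theorem \ref{thm:unique}, written in smoothly conformally compact form, and let $\alpha\in(0,1)$.
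If $g$ is a smooth Einstein metric on $M_0$ with $g-h\in C^{2,\alpha}_\delta(M_0)$ for some $\delta>0$, then $g$ is isometric to $h$.
This applies to every smooth Einstein metric $g\in\WAH^{2,\alpha;1}$ such that $\rho^2g=\rho^2h$ at the points of $\partial M_0$.
\end{theorem}

Theorem \ref{thm:volume} is proved in \S\ref{Volume}, Theorems \ref{thm:unique} and \ref{thm:dominate} in \S\ref{Einstein}, and Theorem \ref{thm:weak} in \S\ref{Weak}.

\section{Model geometries}
\label{Models}

We begin with the normal form of an Einstein metric.

\begin{lemma}[Theorem A of \cite{CDLS}; Chapter 4 of \cite{FG}]
\label{lem:normal}
Let $n\geq3$ and let $g$ be a Poincar\'e--Einstein metric with conformal infinity $[\gamma]$.
After pulling back by a $C^1$ diffeomorphism of collars that fixes $\partial M$, we have $g=\rho^{-2}(d\rho^2+\gamma_\rho)$, with $\gamma_\rho\to\gamma$ as $\rho\to0$.
The family $\gamma_\rho$ is smooth up to $\rho=0$ if $n$ is odd, and is a smooth function of $\rho$ and $\rho^n\log\rho$ if $n$ is even.
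All terms of its expansion preceding $\rho^n$, and the trace of the coefficient of $\rho^n$, are determined by $\gamma$.
\end{lemma}

We always use the smooth structure on $\bar M$ given by this normal form.

Suppose for the moment that $n=3$.
Fix a defining function $\rho_0\leq1$ on $\bar M_0$ with $|d\log\rho_0|_{\breve g}\leq1$; one is obtained by truncating a geodesic defining function.
We say that a Poincar\'e--Einstein metric $h$ on $M_0$ is \Defn{$\eta$-close} to $\breve g$ if
\begin{equation}
\label{close}
|h-\breve g|_{\breve g}\leq\eta
\quad\text{ and }\quad
|W[h]|_h\leq\eta\,\rho_0^2,
\end{equation}
where $W[h]=\Riem[h]+\Id$ is the Weyl curvature.
The metrics in Theorem A of \cite{Lee} are obtained from the inverse function theorem, and satisfy $\rho_0^2h\to\rho_0^2\breve g$ in $C^{2,\beta}(\bar M_0)$ as $\gamma\to\gamma_0$ in $C^{2,\beta}$.
Since $|W[h]|_h=\rho_0^2\,|W[\rho_0^2h]|_{\rho_0^2h}$ and $\breve g$ is conformally flat, they are $\eta$-close to $\breve g$ for any given $\eta>0$, provided that $\mathcal U$ is small.

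In \S\S\ref{Models}--\ref{Volume} we treat two cases simultaneously.
\begin{itemize}
\item[(H)] The target $(Z,h)$ is $\bbH^{n+1}$ with $n\geq2$, and $f\colon\tilde M\to Z$ is a developing map. We set $\eta=0$ and $\err=0$.
\item[(P)] We have $n=3$, the target $(Z,h)$ is the universal cover of $(M_0,h)$, and $h$ is $\eta$-close to $\breve g$ with $\eta$ small. The map $f$ is the lift of a smooth map $M\to M_0$ that identifies a collar of $\partial M$ with a collar of $\partial M_0$ and preserves its orientation. We set $\err=\eta\rho_0^{7/4}$.
\end{itemize}
In both cases we write $h=\rho^{-2}(d\rho^2+\gamma_\rho)$ also for the metric induced by $f$ near $\partial M$.
The definitions of asymptotic metrics and relative volume carry over to case (P), and we assume throughout that
\begin{equation*}
\text{\emph{$g$ is asymptotic to $f$ and $\Ric[g]\geq-ng$.}}
\end{equation*}
Constants $c,C>0$ depend only on $n$ and, in case (P), on $(M_0,\breve g,\rho_0)$.
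The exceptions are the estimates near $\partial M$ in Lemma \ref{lem:geodesics}, Lemma \ref{lem:visual}, and \S\ref{Boundary}, where constants may depend on $g$, $h$, and $f$.

For $\zeta$ in the ideal boundary $\partial_\infty Z$, let $B=B_\zeta$ be the Busemann function, normalized at a base point and decreasing toward $\zeta$.
Set
\begin{equation*}
S=\Hess B-(h-dB\otimes dB),\qquad q=\tr S.
\end{equation*}
Then $S(\nabla B,\cdot)=0$, and $S=0$ in case (H).

\begin{lemma}
\label{lem:busemann}
In case (P) we have $|S|+|\nabla S|\leq C\err$ and
\begin{equation}
\label{q-equation}
dq(\nabla B)=-2q-|S|^2.
\end{equation}
Moreover, if $c$ is the unit-speed ray from $y$ to $\zeta$, then
\begin{equation}
\label{q-integral}
|q(y)|\leq C\int_0^\infty e^{-2s}\,\err(c(s))^2\,ds.
\end{equation}
\end{lemma}

\begin{proof}
Curvature comparison gives $|S|\leq C\eta$.
Along $c$, whose velocity is $-\nabla B$, the Riccati equation reads
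\begin{equation*}
S'=2S+S^2+W(\cdot,c')c'.
\end{equation*}
Hence $|S(y)|\leq C\int_0^\infty e^{-(2-C\eta)s}|W|(c(s))\,ds$.
By \eqref{close} we have $|W|\leq\err$ and $\err(c(s))\leq\err(y)e^{7(1+\eta)s/4}$, so $|S|\leq C\err$.
The trace of the Riccati equation is \eqref{q-equation}, and integrating it gives \eqref{q-integral}.

Interior estimates for the equation $\Delta W=\Riem*W$ give $|\nabla W|\leq C\err$.
Differentiating the Riccati equation, and using $\Hess B\geq0$, we find
\begin{equation*}
|\nabla S|'\geq(2-C\eta)|\nabla S|-C\left(|S|+|W|+|\nabla W|\right).
\end{equation*}
The bound on $\nabla S$ follows in the same way.
To justify integrating from infinity, one makes the computation for the distance from $c(R)$ and lets $R\to\infty$; further differentiation shows likewise that $B$ is smooth.
\end{proof}

We next describe the $h$-geodesics that remain near the boundary.
We lift $\rho$, and the volume form $dA$ of the boundary metric, to the universal cover of $\bar M$, whose boundary we denote by $\partial\tilde M$.
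Let $x\in\tilde M$ be a point with $t=\rho(x)$ small.
For an $h$-unit vector $e$ at $x$, let $c_e$ be the $h$-geodesic with initial velocity $e$, and let $\vartheta\in[0,\pi]$ be the angle between $e$ and the inward unit normal $\nu=\nabla\log\rho$.
Denote by $\lambda$ the uniform probability measure on the unit sphere at $x$, and set $a_n=2^n/\Vol(S^n)$.

\begin{lemma}
\label{lem:geodesics}
There is a constant $C_0$ such that the following hold when $\vartheta\geq C_0t$.
\begin{enumerate}
\item The ray $c_e$ stays in the collar and converges to a point $\xi(e)\in\partial\tilde M$. Its distance from the line $\{\xi(e)\}\times\{\rho>0\}$ tends to zero, and for each $a>0$,
\begin{equation}
\label{height}
\int_0^\infty\rho(c_e(s))^a\,ds\leq C_a\,(t/\vartheta)^a.
\end{equation}
\item The limit $b^h(e)=\lim_{s\to\infty}\big(s+\log\rho(c_e(s))\big)$ exists, the map $\xi$ is a local diffeomorphism, and
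\begin{equation}
\label{exit}
a_ne^{-nb^h}\,\xi^*dA=J\,d\lambda.
\end{equation}
Here $J=1$ in case (H), and $|\log J|\leq C(t/\vartheta)^4$ in case (P).
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\vartheta(s)$ be the angle between $c_e'(s)$ and $\nu$.
The normal form of $h$ gives
\begin{equation*}
(\log\rho)'=\cos\vartheta(s),\qquad \vartheta'(s)=(1+O(\rho))\sin\vartheta(s).
\end{equation*}
Thus $\rho$ has a single maximum along the ray and decays exponentially on either side of it.
Since $(\log(\rho/\sin\vartheta(s)))'=O(|\rho'|)$, the maximum is at most $Ct/\vartheta$, and $\sin\vartheta(s)=O(\rho)$ as $s\to\infty$.
This proves the first claim and the existence of $b^h$.

The final part of $c_e$, parametrized by $\rho$, is smooth in $(\rho,e)$ up to $\rho=0$, and so is $s+\log\rho$; see \cite[\S2]{GGSU}.
In the polar coordinates $(s,e)$, the volume form $\rho^{-n-1}d\rho\,dA_{\gamma_\rho}$ is therefore asymptotic to $e^{n(s-b^h)}ds\,\xi^*dA$.
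This gives \eqref{exit}, with $J$ the limit of the polar volume density divided by $\sinh^ns$.

To estimate $J$, write the shape operator of the distance spheres along $f\circ c_e$ as $\coth(s)\Id+T$.
Then $|T|\leq C\eta$, $T(0)=0$, and
\begin{equation*}
T'+2\coth(s)T+T^2=-W(\cdot,c_e')c_e'.
\end{equation*}
Pairing with $T$ gives $\int|T|^2\leq C\int|W|^2$.
Taking the trace gives $\tr T\leq0$ and $2\int|\tr T|\leq\int|T|^2$.
Since $\log J=\int\tr T$, the estimate follows from \eqref{close} and \eqref{height}.
\end{proof}

The lines $\rho\mapsto(\xi,\rho)$ are $h$-geodesics, so their images under $f$ have endpoints $f_\infty(\xi)\in\partial_\infty Z$.
If we use $df$ to identify the unit sphere at $x$ with $\partial_\infty Z$, then $f_\infty(\xi(e))=e$.
In particular, $e\mapsto\xi(e)$ is injective, and $f_\infty$ is continuous and locally injective.

\section{The barycenter map}
\label{Barycenter}

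Let $d$ denote distance in $(\tilde M,g)$.
For $\xi\in\partial\tilde M$ define
\begin{equation}
\label{define-b}
b_\xi(x)=\lim_{\rho\to0}\big(d(x,(\xi,\rho))+\log\rho\big).
\end{equation}
By \eqref{asymptotic}, the $g$-norms of $\rho\partial_\rho$ and $d\log\rho$ are both $1+O(\rho^n)$.
The first fact makes the expression in \eqref{define-b} monotone up to an error $O(\rho^n)$, and the second bounds it below.
The limit therefore exists.
It is measurable in $\xi$ and $1$-Lipschitz in $x$.
The \Defn{visual measure} of $x$ is
\begin{equation*}
d\mu_x=a_n\,e^{-nb_\xi(x)}\,dA(\xi).
\end{equation*}
The next lemma is the only place in the proof of Theorem \ref{thm:volume} where the Ricci curvature is used.

\begin{lemma}
\label{lem:visual}
For every $x\in\tilde M$ we have $0<\mu_x(\partial\tilde M)\leq1$.
\end{lemma}

\begin{proof}
For $p>n$, Bishop's inequality gives
\begin{equation*}
(p-n)\int_{\tilde M}e^{-p\,d(x,\cdot)}\,dV_g\leq(p-n)\Vol(S^n)\int_0^\infty e^{-pr}\sinh^nr\,dr\leq a_n^{-1}.
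\end{equation*}
On the collar, with $r=-\log\rho$, we have $dV_g=(1+o(1))e^{nr}dr\,dA$.
For each $\xi$, the contribution of the line over $\xi$ to the left side tends to $e^{-nb_\xi(x)}$ as $p\downarrow n$.
Fatou's lemma completes the proof.
\end{proof}

Let $\sigma_x=(f_\infty)_*\mu_x$.
This measure has no atoms, because $f_\infty$ is locally injective.
As in \cite{BCG}, the function $y\mapsto\int B_\zeta(y)\,d\sigma_x(\zeta)$ is then proper and has positive definite Hessian, and we let $F(x)$ be its minimum point.
The \Defn{barycenter map} $F\colon\tilde M\to Z$ is equivariant.
It is locally Lipschitz by the implicit function theorem, since $\mu_x\leq e^{n\,d(x,x')}\mu_{x'}$.

For almost every $x$, the map $F$ is differentiable at $x$, and so is $b_\xi$ for almost every $\xi$.
At such a point let $\E$ denote the average with respect to $\mu_x$, and put
\begin{equation*}
U=\nabla B_{f_\infty(\xi)}(F(x)),\qquad X=\nabla b_\xi(x),\qquad H=\E[U\otimes U].
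\end{equation*}
Thus $|U|=1$, $|X|\leq1$, $\tr H=1$, and $\E[U]=0$.
The endomorphism $H$ is defined and continuous everywhere.
Differentiating the identity $\int U\,d\mu_x=0$, we obtain
\begin{equation}
\label{dF}
K\circ dF=n\,\E[U\otimes X],\qquad K=\Id-H+\E[S].
\end{equation}
We measure the failure of $F$ to be an isometry by the \Defn{defect}
\begin{equation*}
\Def(x)=\Big|H-\frac{\Id}{n+1}\Big|^2+\min_O\,\E\big[|U-OX|^2\big],
\end{equation*}
where $O$ ranges over the orientation-preserving isometries $T_x\tilde M\to T_{F(x)}Z$.
The defect descends to $M$, and $\Def\leq5$.

\begin{lemma}
\label{lem:algebra}
The number $j=\det\big(n(\Id-H)^{-1}\E[U\otimes X]\big)$ satisfies $j\leq1-c\Def$.
\end{lemma}

\begin{proof}
Let $N=n+1$.
We may assume that $j>0$, so that $H$ is invertible.
Propositions B.1 and B.5 of \cite{BCG} state that for $N\geq3$ and any positive definite $H$ of trace one,
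\begin{equation*}
\kappa:=\frac{n^N\det(NH)^{1/2}}{N^N\det(\Id-H)}\leq1-c\,|H-\Id/N|^2.
\end{equation*}
Put $U'=(NH)^{-1/2}U$ and $A=N\,\E[U'\otimes X]$, so that $\E[U'\otimes U']=\Id/N$ and $j=\kappa\det A$.
From $0\leq\E|X-A^TU'|^2=\E|X|^2-|A|^2/N$ we get $|A|^2\leq N$, and hence $0<\det A\leq1$.
If $O$ is the orthogonal factor in the polar decomposition of $A$, then the arithmetic--geometric mean inequality gives
\begin{equation*}
\E|U'-OX|^2\leq2-2(\det A)^{1/N}\leq2(1-\det A).
\end{equation*}
Also $\E|U-U'|^2\leq N|H-\Id/N|^2$.
Therefore $\Def\leq C(1-\kappa)+C(1-\det A)\leq C(1-j)$.
\end{proof}

In case (H) the Jacobian of $F$ is $j$.
In case (P) it contains an additional term that is linear in $q$.
This term is only of order $\rho_0^2$ in general, which is not integrable, and we remove it by moving $F$ slightly.

\begin{proposition}
\label{prop:jacobian}
There is an equivariant, locally Lipschitz map $\hat F\colon\tilde M\to Z$, equal to $F$ in case (H), such that $d_Z(\hat F,F)\leq\E|q|$ and
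\begin{equation}
\label{jacobian}
\hat F^*\omega\leq(1-c\Def)\,dV_g\quad\text{almost everywhere},\qquad\text{where }\ \omega=\frac{dV_h}{1+C\err^2}.
\end{equation}
\end{proposition}

\begin{proof}
Only case (P) remains.
Let $\psi(H)\in[0,1]$ be a smooth function of $|H-\Id/4|^2$ that equals one where $|H-\Id/4|\leq1/16$ and vanishes where $|H-\Id/4|\geq1/8$.
Define
\begin{equation*}
v=-\tfrac23\,\psi(H)\,\E[qU],\qquad\hat F=\exp_Fv.
\end{equation*}
In this proof $q$, $S$, and $\err$ are evaluated at $F(x)$, and $O(\cdot)$ has uniform constants.

By Lemma \ref{lem:busemann}, and since $S(U,\cdot)=0$, we have
\begin{equation*}
(1-C\err)(\Id-H)\leq K\leq(1+C\err)(\Id-H).
\end{equation*}
Hence $\Jac F\leq1-c\Def+C\err$.
On the support of $\psi(H)$, formula \eqref{dF} bounds $dF$.
There $H$ is uniformly Lipschitz, $|v|+|\nabla v|\leq C\err$, and, after parallel transport,
\begin{equation}
\label{dFhat}
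d\hat F=dF+\nabla v+O(\err^2).
\end{equation}
So $\Jac\hat F\leq1-c\Def+C\err$ everywhere.
At points where $\Def$ exceeds a small fixed constant this gives $\Jac\hat F\leq1-c\Def/2$, provided that $\eta$ is small.

At the remaining points $\psi(H)=1$ nearby.
If $O$ realizes the minimum in the definition of $\Def$, then \eqref{dF} gives
\begin{equation}
\label{dF-near}
dF=O+O(\Def^{1/2}+\err).
\end{equation}
Write $\mathcal R$ for any term bounded by $C(\err\Def^{1/2}+\err^2)$.
Since $(\Id-H)^{-1}=\frac43\Id+O(\Def^{1/2})$, expanding $\det K$ yields
\begin{equation}
\label{first-order}
\Jac F=j\,\big(1-\tfrac43\E[q]+\mathcal R\big).
\end{equation}
On the other hand, for $u\in T_x\tilde M$,
\begin{equation*}
-\tfrac32\nabla_uv=\E\big[dq(dFu)\,U+q\,\nabla_{dFu}U\big]-3\,\E\big[q\,\langle X-\E X,u\rangle\,U\big].
\end{equation*}
The trace of $\nabla U$ is $3+q$.
Also $|\E X|\leq\Def^{1/2}$, because $\E U=0$, and \eqref{dF-near} gives $\E|\langle X,dF^{-1}U\rangle-1|\leq C(\Def^{1/2}+\err)$.
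Using \eqref{q-equation}, we conclude that
\begin{equation*}
-\tfrac32\tr(\nabla v\circ dF^{-1})=\E[dq(U)]+3\E[q]-3\E[q]+\mathcal R=-2\E[q]+\mathcal R.
\end{equation*}
By \eqref{dFhat} we have $\Jac\hat F=\Jac F\,(1+\frac43\E[q]+\mathcal R)$, and the linear term cancels against that in \eqref{first-order}.
Thus
\begin{equation*}
\Jac\hat F\leq j+\mathcal R\leq1-c\Def/2+C\err^2.
\end{equation*}
The values of $\err$ at $F(x)$ and $\hat F(x)$ are comparable, so \eqref{jacobian} follows after adjusting the constants.
\end{proof}

\section{Behavior near the boundary}
\label{Boundary}

For $x$ near the boundary, let $w(x)\in T_x\tilde M$ be the vector determined by $\hat F(x)=\exp_{f(x)}(df\,w(x))$.
It descends to a vector field on a collar of $\partial M$.

\begin{proposition}
\label{prop:boundary}
Uniformly as $\rho\to0$, both $d_Z(F,f)$ and $|w|_h$ are $O(\rho^n|\log\rho|)$, and
\begin{equation}
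\label{outward}
\langle w,\nu\rangle_h\leq o(\rho^n).
\end{equation}
\end{proposition}

\begin{proof}
Fix $x$, put $t=\rho(x)$, and regard $\sigma=\sigma_x$ as a measure on the unit sphere at $x$.
We compare it with $\lambda$.

Suppose that $\vartheta\geq C_0t$.
The $g$-speed of $c_e$ is at most $1+\frac12k(c_e',c_e')$, and $c_e$ is asymptotic to the line over $\xi(e)$.
Hence
\begin{equation*}
b_{\xi(e)}(x)\leq b^h(e)+I(e),\qquad\text{where }\ I(e)=\frac12\int_0^\infty k(c_e',c_e')\,ds.
\end{equation*}
By \eqref{asymptotic} and \eqref{height}, $|I|\leq C(t/\vartheta)^n$.
Define
\begin{equation*}
m=\begin{cases}-nI+\log J&\text{if }\vartheta\geq C_0t,\\-1&\text{if }\vartheta<C_0t.\end{cases}
\end{equation*}
The map $\xi$ is injective and $f_\infty\circ\xi$ is the identity, so \eqref{exit} and the inequality $e^m\geq1+m$ give
\begin{equation}
\label{lower}
\sigma\geq(1+m)\,\lambda.
\end{equation}
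Now $|m|\leq C\min\{1,(t/\vartheta)^n\}$, and the distribution of $\vartheta$ under $\lambda$ has density at most $C\vartheta^{n-1}$.
Since $\sigma$ has mass at most one by Lemma \ref{lem:visual}, the lower bound \eqref{lower} controls the total variation:
\begin{equation}
\label{variation}
\|\sigma-\lambda\|\leq2\int|m|\,d\lambda=O(t^n|\log t|).
\end{equation}

The function $\int B_\zeta\,d\sigma$ has gradient $-\int e\,d(\sigma-\lambda)$ at $f(x)$.
Its Hessian there is $\frac n{n+1}\Id+O(\err+\|\sigma-\lambda\|)$, and its third derivatives are bounded.
Its minimum point is consequently $F(x)=\exp_{f(x)}(df\,w_0)$, where
\begin{equation}
\label{w0}
w_0=\frac{n+1}n\int e\,d(\sigma-\lambda)+o(t^n).
\end{equation}

Next we check that $w-w_0=o(t^n)$ in case (P).
By Lemma \ref{lem:busemann} and \eqref{variation}, it is enough to show that $\int|q(f(x))|\,d\lambda=o(t^3)$.
The set $\{\vartheta<C_0t\}$ contributes $O(t^{7/4}t^3)$.
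On its complement we use \eqref{q-integral}, \eqref{height}, and $\rho(c_e(s))\leq te^s$ to get
\begin{equation*}
|q(f(x))|\leq Ct^2\int_0^\infty\rho(c_e(s))^{3/2}\,ds\leq Ct^{7/2}\vartheta^{-3/2},
\end{equation*}
whose integral is $O(t^{7/2})$.
This proves the first assertion, and reduces \eqref{outward} to an estimate for the normal component of \eqref{w0}.

Using Lemma \ref{lem:visual} once more, and then \eqref{lower}, we find
\begin{equation*}
\int\cos\vartheta\,d(\sigma-\lambda)\leq-\int(1-\cos\vartheta)\,d(\sigma-\lambda)\leq-\int(1-\cos\vartheta)\,m\,d\lambda.
\end{equation*}
In the last integral the set $\{\vartheta<C_0t\}$ contributes $O(t^{n+2})$.
The term $\log J$, which is present only when $n=3$, contributes $O(t^4)$.
It remains to show that
\begin{equation}
\label{linear}
t^{-n}\int_{\{\vartheta\geq C_0t\}}(1-\cos\vartheta)\,I\,d\lambda\to0.
\end{equation}

It suffices to verify this along a sequence of points converging in $\bar M$ to some $y\in\partial M$.
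Dilate boundary coordinates by $t^{-1}$.
Then $h$ converges to the metric of the half-space $\{z>0\}$, and $t^{-n}k$ converges to $z^n\mu(y)$, where $\mu(y)$ is regarded as a constant matrix in the standard orthonormal frame.
Hence $t^{-n}I(e)$ converges to the corresponding integral along a hyperbolic ray.
The integrand in \eqref{linear}, including the factor $t^{-n}$, is bounded by $C\vartheta^{2-n}$, so dominated convergence applies.
The limit is a linear function of the symmetric matrix $\mu(y)$ that is invariant under the orthogonal group of $T_y\partial M$.
Any such function is a combination of the trace and the normal--normal component, and both of these vanish.
\end{proof}

\section{The volume inequality}
\label{Volume}

\begin{proposition}
\label{prop:volume}
In both cases (H) and (P) we have
\begin{equation*}
V(g,f)\geq c\int_M\Def\,dV_g-C\eta^2.
\end{equation*}
\end{proposition}

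\begin{proof}
Let $F_s$, for $0\leq s\leq1$, be the geodesic homotopy from $f$ to $\hat F$.
It is equivariant and locally Lipschitz.
Over a thin collar we have $F_s=f\circ\Psi_s$, where $\Psi_s=\exp^h(sw)$.
Proposition \ref{prop:boundary} gives
\begin{equation*}
\log\rho(\Psi_1(x))=\log\rho(x)+\langle w,\nu\rangle_h+O(|w|_h^2)\leq\log\rho(x)+o(\rho(x)^n).
\end{equation*}
Therefore there are numbers $\epsilon'=\epsilon(1+o(\epsilon^n))$, with $\epsilon'>\epsilon$, such that $\rho(x)\leq\epsilon$ implies $\rho(\Psi_1(x))\leq\epsilon'$.
Choose $\epsilon''=\epsilon(1+o(\epsilon^n))$ with $\epsilon''>\epsilon'$.
Let $\varphi$ be a smooth function with values in $[0,1]$ that vanishes on $(0,\epsilon']$ and equals one on $[\epsilon'',\infty)$.

Consider the $(n+1)$-form on $M\times[0,1]$ that equals $\varphi(\rho\circ\Psi_s)\,F_s^*\omega$ over the collar and $F_s^*\omega$ elsewhere, the pullbacks being taken by the whole homotopy.
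For small $\epsilon$ it is well defined and compactly supported.
Locally it is the pullback of a smooth top-degree form on $Z$ by a Lipschitz map, so it is closed.
By Stokes' theorem its integrals over $M\times\{0\}$ and $M\times\{1\}$ agree.
On $M\times\{1\}$ it vanishes where $\rho\leq\epsilon$.
Thus \eqref{jacobian}, in which we may assume that $c\Def\leq1$, gives
\begin{equation*}
\int_M\varphi(\rho)\,f^*\omega\leq\int_{\{\rho>\epsilon\}}(1-c\Def)\,dV_g.
\end{equation*}
The shell $\{\epsilon<\rho<\epsilon''\}$ has $h$-volume $o(1)$, so the left side is $\int_{\{\rho>\epsilon\}}f^*\omega+o(1)$.

In case (H) we have $\omega=dV_h$, and we are done.
In case (P) the map $f$ has degree one, and so
\begin{equation*}
\int_Mf^*(dV_h-\omega)=\int_{M_0}(dV_h-\omega)\leq C\eta^2\int_{M_0}\rho_0^{7/2}\,dV_{\breve g}.
\end{equation*}
The last integral is finite because $7/2>n=3$.
\end{proof}

We shall use the Riemannian form of Reshetnyak's rigidity theorem \cite{KMS}: a locally Lipschitz map between oriented Riemannian manifolds of equal dimension, whose differential is almost everywhere an orientation-preserving isometry, is a smooth local isometry.

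\begin{proof}[Proof of Theorem \ref{thm:volume}]
The inequality is case (H) of Proposition \ref{prop:volume}.
If $V(g,f)=0$, then $\Def=0$ almost everywhere.
Then $H=\Id/(n+1)$ and $U=OX$, so \eqref{dF} gives $dF=O$.
Hence $F$ is a local isometry from the complete manifold $\tilde M$ to $\bbH^{n+1}$, and is therefore an isometry.
By Proposition \ref{prop:boundary}, its distance from $f$ tends to zero as $\rho\to0$.
\end{proof}

\section{Einstein metrics in dimension four}
\label{Einstein}

Suppose that $n=3$ and that $h$ is $\eta$-close to $\breve g$.
Let $M$ dominate $M_0$, and let $g$ be a Poincar\'e--Einstein metric on $M$ with the same conformal infinity as $h$.
Put both metrics in the normal form of Lemma \ref{lem:normal}, using the same boundary metric.
We deform the dominating map, relative to the boundary, to a smooth map $f\colon M\to M_0$ that identifies the two collars.
We are then in case (P), and $k=g-h$ is $O(\rho^3)$ together with all of its covariant derivatives.
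The relative volume $V(g,f)$ is the difference of the renormalized volumes.

For a Poincar\'e--Einstein $4$-manifold with renormalized volume $V$, the Chern--Gauss--Bonnet formula \cite{Anderson01} and the signature formula \cite{Hitchin} read
\begin{equation*}
8\pi^2\chi=\|W\|_{L^2}^2+6V,\qquad
12\pi^2\tau=\|W^+\|_{L^2}^2-\|W^-\|_{L^2}^2+\mathcal E.
\end{equation*}
Here $W$ is normed as an operator on $2$-forms, and $\mathcal E$, a multiple of the eta invariant, depends only on the oriented conformal infinity.
By \eqref{close} we have $\|W[h]\|_{L^2}^2\leq C\eta^2$.
Subtracting the formulas for $h$ from those for $g$, and applying Proposition \ref{prop:volume}, we obtain
\begin{align}
\label{master}
8\pi^2\big(\chi(M)-\chi(M_0)\big)&\geq\|W[g]\|_{L^2}^2+c\int_M\Def\,dV_g-C\eta^2,\\
\label{signature}
12\pi^2\,|\tau(M)-\tau(M_0)|&\leq\|W[g]\|_{L^2}^2+C\eta^2.
\end{align}
We stress that the constants do not depend on $(M,g)$.

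If $h=\breve g$, we may take $\eta=0$.
Then $\chi(M)=\chi(M_0)$ forces $\Def=0$, and $F$ is an isometry as in the proof of Theorem \ref{thm:volume}.
For $\eta>0$ we need two further lemmas.
In both of them we regard $F$ as a map $M\to M_0$.

\begin{lemma}
\label{lem:almost}
For every $\delta>0$ there is $\eta_0>0$ such that the following holds.
If $\eta\leq\eta_0$ and $\chi(M)=\chi(M_0)$, then there is a diffeomorphism $G\colon M\to M_0$ with
\begin{equation*}
\sup_Md(G,F)\leq\delta\quad\text{ and }\quad\|G_*g-h\|_{C^4(M_0,h)}\leq\delta.
\end{equation*}
\end{lemma}

\begin{proof}
Consider a sequence of such data $(M_i,g_i,h_i)$ with $\eta_i\to0$.
By \eqref{master},
\begin{equation}
\label{vanishing}
\int_{M_i}\left(|W[g_i]|^2+\Def_i\right)dV_{g_i}\to0.
\end{equation}

We first make the following claim.
Suppose that the unit balls about points $x_i\in M_i$ have volumes bounded below.
Then, along a subsequence, $(M_i,g_i,x_i)$ converges smoothly to a complete hyperbolic manifold, $(M_0,h_i,F_i(x_i))$ converges smoothly to $(M_0,\breve g)$ or to $\bbH^4$, and $F_i$ converges locally uniformly to a Riemannian covering between the limits.

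Indeed, the Bishop--Gromov inequality gives lower volume bounds at bounded distance from $x_i$.
The $\epsilon$-regularity theorem for noncollapsed Einstein $4$-manifolds \cite{Anderson89}, \cite{BKN} bounds the curvature on any ball where its $L^2$ norm is small.
By \eqref{vanishing} it applies on balls of a fixed small radius, and the first limit exists and is hyperbolic.
The second limit exists by \eqref{close}.

Where $|H_i-\Id/4|<1/8$, formula \eqref{dF} bounds $dF_i$.
The functions $\min\{|H_i-\Id/4|,1/8\}$ are therefore uniformly Lipschitz.
They tend to zero in $L^2$ by \eqref{vanishing}, and hence uniformly at bounded distance from $x_i$.
Thus the maps $F_i$ are locally uniformly Lipschitz and subconverge.
By \eqref{dF-near} and \eqref{vanishing}, the distance from $dF_i$ to the orientation-preserving isometries tends to zero in $L^2_{\mathrm{loc}}$.
The limit map is then $1$-Lipschitz, and has Jacobian one by the weak continuity of Jacobians.
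By Reshetnyak's theorem it is a local isometry, and the claim follows.

Let $2v_0>0$ be the infimum of the volumes of unit balls in $(M_0,\breve g)$.
For each $i$, unit balls near $\partial M_i$ have volume greater than $v_0$.
If some unit ball of $M_i$ had volume less than $v_0$, then by connectedness another would have volume exactly $v_0$.
This cannot happen for infinitely many $i$, since every unit ball in a Riemannian cover of $M_0$ has volume at least $2v_0$.
Consequently the claim applies to \emph{every} sequence $x_i$, and the injectivity radii of the $M_i$ are bounded below.

Fix a smooth radial kernel supported within a small fixed radius.
Let $G_i(x)$ be the center of mass in $Z$ of the values of $F_i$ near $x$, weighted by this kernel.
The maps $G_i$ are smooth and equivariant.
Taking this center of mass leaves a local isometry of hyperbolic space unchanged, and converts uniform convergence of maps into smooth convergence.
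The claim therefore shows that $d(G_i,F_i)\to0$ and $G_i^*h_i-g_i\to0$ with all derivatives, uniformly on $M_i$.
For large $i$, then, $G_i$ is a covering map.
It lies at bounded distance from $f_i$ by Proposition \ref{prop:boundary}, so it is properly homotopic to $f_i$ and has degree one.
Hence it is a diffeomorphism.
\end{proof}

We recall the Einstein equation in harmonic gauge; see \cite{Lee}, \cite{CDLS}.
If $h+\ell$ is Einstein and the identity map from $h+\ell$ to $h$ is harmonic, then
\begin{equation}
\label{gauged}
P\ell:=\nabla^*\nabla\ell-2\mathring R\ell=Q(\ell).
\end{equation}
Here $\mathring R$ is the action of the curvature of $h$ on symmetric $2$-tensors.
The term $Q(\ell)$ is a sum of contractions of $\ell\otimes\nabla^2\ell$, $\nabla\ell\otimes\nabla\ell$, and $\ell\otimes\ell$, with coefficients that are bounded when $\ell$ is small.

On pure-trace tensors $P=\nabla^*\nabla+6$.
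On trace-free tensors $\mathring R=\Id+O(\eta)$, and Koiso's identity \cite[12.69]{Besse} gives $\|\nabla\ell\|_{L^2}^2\geq(4-C\eta)\|\ell\|_{L^2}^2$.
Thus for small $\eta$,
\begin{equation}
\label{coercive}
\int_{M_0}\langle P\ell,\ell\rangle\,dV_h\geq c\,\|\ell\|_{H^1}^2\qquad\text{for all }\ell\in H^2.
\end{equation}

\begin{lemma}
\label{lem:local}
If $\eta$ and $\delta$ are sufficiently small, and $G$ is as in Lemma \ref{lem:almost}, then there is an isometry $u\colon(M,g)\to(M_0,h)$ with $d(u,f)=O(\rho^2)$.
\end{lemma}

\begin{proof}
The linearization of the tension field at the identity of $(M_0,h)$ is $-(\nabla^*\nabla+3)$.
By the maximum principle and Schauder estimates, this operator is invertible on unweighted H\"older spaces, with bounds independent of $h$.
The implicit function theorem therefore provides a harmonic diffeomorphism $u\colon(M,g)\to(M_0,h)$ such that $d(u,G)\leq C\delta$ and $\ell=u_*g-h$ satisfies $\|\ell\|_{C^2}\leq C\delta$.

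We show that $\ell$ decays.
By Proposition \ref{prop:boundary}, the function $r=d(u,f)$ is at most $C\delta$ on some collar.
There both maps are nearly isometric, and the tension field of $f$ is $O(\rho^3)$.
If the sectional curvature of $Z$ is at most $-\kappa^2$, the Hessian of the distance function on $Z\times Z$, evaluated on a pair of vectors $(Y_1,Y_2)$, is at least
\begin{equation*}
\kappa\tanh(\kappa r/2)\big(|Y_1^\perp|^2+|Y_2^\perp|^2\big),
\end{equation*}
where $\perp$ denotes the component normal to the connecting geodesic.
Summing over an orthonormal frame of $M$, with $\kappa$ close to one, we obtain
\begin{equation*}
\Delta_gr\geq2r-O(\rho^3)\qquad\text{wherever }r>0.
\end{equation*}
Since $\Delta_g\rho^a=(a(a-3)+o(1))\rho^a$, the maximum principle on a thinner collar gives $r\leq A\rho^2+\epsilon\rho^{-1/4}$, for some constant $A$ and all $\epsilon>0$.
Hence $r=O(\rho^2)$.

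In local coordinates of unit size, the difference of $u$ and $f$ satisfies a uniformly elliptic linear system whose right side is $O(\rho^3)$.
By Schauder estimates its derivatives are also $O(\rho^2)$.
Thus $\ell$ and its first two covariant derivatives are $O(\rho^2)$, and so $\ell\in H^2$.
Pairing \eqref{gauged} with $\ell$ and using \eqref{coercive}, we find
\begin{equation*}
c\,\|\ell\|_{H^1}^2\leq C\|\ell\|_{C^2}\|\ell\|_{H^1}^2\leq C\delta\,\|\ell\|_{H^1}^2.
\end{equation*}
For small $\delta$ it follows that $\ell=0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:unique} and \ref{thm:dominate}]
Fix $\delta$ as in Lemma \ref{lem:local}, and then $\eta$ small enough for Lemmas \ref{lem:almost} and \ref{lem:local}.
As explained in \S\ref{Models}, we may choose $\mathcal U$ so that each smooth $\gamma\in\mathcal U$ has a filling $h$ that is $\eta$-close to $\breve g$.
From \eqref{master} and \eqref{signature} we get
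\begin{equation*}
\chi(M)-\chi(M_0)\geq\tfrac32|\tau(M)-\tau(M_0)|-C\eta^2.
\end{equation*}
The two sides of \eqref{HT} are multiples of $1/2$, so \eqref{HT} holds once $C\eta^2<1/2$.
If $\chi(M)=\chi(M_0)$, the two lemmas produce an isometry whose distance from $f$ tends to zero at infinity.
It extends continuously to the boundary, where it agrees with $f$.
This proves Theorem \ref{thm:dominate}, and Theorem \ref{thm:unique} is the case $M=M_0$.
\end{proof}

\section{Weakly asymptotically hyperbolic Einstein metrics}
\label{Weak}

We use two results from \cite{AILS}, which extend those of \cite{Lee}.
Let $\mathcal P$ be a formally self-adjoint, second-order, geometric elliptic operator with an $L^2$ estimate near infinity, and let $R$ be its indicial radius.
Theorem 1.6 of \cite{AILS} states that $\mathcal P\colon C^{k,\alpha}_\delta\to C^{k-2,\alpha}_\delta$ is Fredholm of index zero, with kernel equal to its $L^2$ kernel, when $|\delta-n/2|<R$.
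Lemma 5.6 of \cite{AILS} states that if $\delta$ and $\delta'$ are both in this range, then $u\in C^0_\delta$ and $\mathcal Pu\in C^{k-2,\alpha}_{\delta'}$ imply $u\in C^{k,\alpha}_{\delta'}$.
For $n=3$, the indicial radius of $\nabla^*\nabla+3$ on vector fields is $5/2$, and that of the operator $P$ in \eqref{gauged} is $3/2$; see \cite[Chapter 7]{Lee}.

\begin{proof}[Proof of Theorem \ref{thm:weak}]
We may assume that $\delta<1$.
Let $\varphi$ be a compactly supported cutoff function equal to one near zero, and put
\begin{equation*}
g_\epsilon=h+\varphi(\rho/\epsilon)(g-h).
\end{equation*}
Then $g_\epsilon=g$ near $\partial M_0$, and $g_\epsilon\to h$ in $C^{2,\alpha}_{\delta/2}$ as $\epsilon\to0$.
The operator $\nabla^*\nabla+3$ is an isomorphism $C^{3,\alpha}_{\delta/2}\to C^{1,\alpha}_{\delta/2}$.
For small $\epsilon$, the implicit function theorem thus gives a harmonic diffeomorphism $u=\exp^hY$ from $g_\epsilon$ to $h$, with $Y\in C^{3,\alpha}_{\delta/2}$; compare \cite[\S4]{CDLS}.

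The tensor $\ell=u_*g-h$ lies in $C^{2,\alpha}_{\delta/2}$ and satisfies \eqref{gauged} near $\partial M_0$.
Hence $\ell\in C^{2,\alpha}_{\delta'}$, with $\delta'>0$, implies $P\ell\in C^{0,\alpha}_{2\delta'}$.
Repeated application of Lemma 5.6 of \cite{AILS} shows that $\ell\in C^{2,\alpha}_{\delta'}$ for every $\delta'<3$.
Taking $\delta'=2+\alpha$, we see from Lemma 2.1 of \cite{AILS} that $\rho^2\ell$ belongs to $C^{2,\alpha}(\bar M_0)$ and vanishes on $\partial M_0$.
So $u_*g$ is a Poincar\'e--Einstein metric with conformal infinity $[\gamma]$, and Theorem \ref{thm:unique} applies.

Finally, if $g\in\WAH^{2,\alpha;1}$ and $\rho^2g=\rho^2h$ along $\partial M_0$, then $g-h\in C^{2,\alpha}_1(M_0)$ by Lemma 2.3 of \cite{AILS}.
\end{proof}

\end{document}
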